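\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cjt}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tA}{\tilde A}
\newcommand{\tB}{\tilde B}
\newenvironment{prf}[1][Proof]{\noindent{\it #1.}\ }{\hfill$\Box$\medskip}

\begin{document}

\title{One Symmetry Implies Integrability for Regular Scalar Evolution Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove, with no homogeneity assumption, that a scalar evolution equation which is analytic and nondegenerate near a constant function and has one higher symmetry has infinitely many, and commutes with an equation of order 2, 3 or 5.
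\end{abstract}

\section{Introduction}

A scalar evolution equation of order $N\ge2$ has the form
\begin{equation}\label{eq}
u_t=K(u,u_1,\dots,u_N),\qquad u_j=\p_x^ju.
\end{equation}
We call it \emph{regular} if $K$ is analytic near the jet $(c,0,\dots,0)$ of some constant function and the separant $\p K/\p u_N$ does not vanish there. The constant need not be a solution, and we shift it to $c=0$. Every polynomial equation
\begin{equation}\label{poly}
u_t=u_N+P(u,u_1,\dots,u_{N-1})
\end{equation}
is regular, and regular equations may also be non-polynomial or fully nonlinear. A \emph{symmetry} is a function $S(u,\dots,u_m)$, analytic near the same jet, whose flow commutes with (\ref{eq}). It is a \emph{higher symmetry} if $S-\lambda K$ has order at least two for every constant $\lambda$. The equation is \emph{integrable} if it has symmetries of arbitrarily high order.

Two old conjectures underlie the classification of such equations. The first, due to Fokas \cite{F1,F2}, says that one higher symmetry implies integrability. Its analogue for systems is false \cite{BSW}. The second says that every integrable equation is a symmetry of an equation of order 2, 3 or 5. These are the orders for which extensive lists have been compiled \cite{MSS,MS}.

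The strongest results known to us are those of Sanders and Wang. They proved both statements for the equations (\ref{poly}) that are \emph{homogeneous} when $u_j$ is given the weight $\lambda+j$ with $\lambda>0$ \cite{SW1}, and they later treated the weight $\lambda=0$ \cite{SW2}. For inhomogeneous equations, the perturbative approach of Mikhailov and Novikov \cite{MN} supplies necessary conditions of integrability. The conjectures do not follow from the homogeneous case by passing to leading terms, because terms of lower weight may destroy a symmetry of the leading part. The classification of formal deformations of the Hopf equation \cite{LZ2,ALM,HI} is a different problem, since the equations there may have infinite order.

In this paper we prove both conjectures for all regular equations. Our method resembles the one by which Liu and Zhang \cite{LZ} classified quasitrivial deformations of bihamiltonian structures. One removes the deformation by a singular change of variables, called a quasi-Miura transformation \cite{DZ}, and then uses the polynomiality of the deformed objects to locate its singularities. They turn out to be confined to the lowest orders, which then determine everything else. In \cite{LZ} the singularities lie on $u_x=0$. Here the undeformed object is the linear part of (\ref{eq}), and the singularities are poles of Fourier symbols. Our main results are the following.

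\begin{thm}\label{main1}
Suppose that a regular equation has a higher symmetry. Then the set of orders $r\ge2$ of its symmetries is one of
$$
\Sigma_2=\{2,3,4,\dots\},\quad \Sigma_3=\{3,5,7,\dots\},\quad
\Sigma_5=\{r\ge5:\ r\equiv\pm1 \bmod 6\}.
$$
There are pairwise commuting symmetries $Q^{(r)}$, one of each of these orders, and every symmetry is a linear combination of them plus a symmetry of order at most one. In particular the equation is integrable, and it is a symmetry of a regular integrable equation of order $2$, $3$ or $5$.
\end{thm}

By a \emph{Miura transformation} we mean a formal substitution $u\mapsto u+\cdots$ whose term of each degree $k\ge2$ in $u,u_1,u_2,\dots$ is a polynomial.

\begin{thm}\label{main2}
Consider two regular equations which have the solution $u=0$ and possess higher symmetries. They are related by a Miura transformation if and only if they are so related modulo terms of degree four and higher.
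\end{thm}

\begin{cor}\label{maincor}
A polynomial equation (\ref{poly}) with one higher symmetry has polynomial symmetries of arbitrarily high order.
\end{cor}

The statement about orders is false without regularity, as an example in Section \ref{sec5} shows. We do not decide whether the conjecture of Fokas holds for equations that are not regular or that depend explicitly on $x$.

The symbolic calculus goes back to Gel'fand and Dikii \cite{GD}. The reduction to quadratic and cubic terms by a coprimality argument, and the use of a theorem of Beukers \cite{B}, come from \cite{SW1}. Resonant manifolds were studied in this context by Zakharov and Schulman \cite{ZS}. The main new step is Lemma \ref{boot}, a divisibility relation which determines the poles without any classification of equations. It resembles the bootstrap principle for factorized scattering, where the residues $\pm1$ modulo $6$ also occur \cite{Z}.

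Section \ref{sec2} sets up the calculus, and Section \ref{sec3} constructs the quasi-Miura transformation. Its poles are computed in Section \ref{sec4}, where the main results are proved. Section \ref{sec5} contains examples.

\section{Evolutionary vector fields and their symbols}\label{sec2}

Let $\cA$ be the ring of germs at the origin of analytic functions of finitely many of the variables $u=u_0,u_1,u_2,\dots$. We also use formal series in these variables. The \emph{order} of $F$ is the largest $j$ for which $u_j$ occurs in $F$. Put
$$
D=\sum_j u_{j+1}\p_{u_j},\qquad F_*=\sum_jF_{u_j}D^j,\qquad \p_F=\sum_j(D^jF)\,\p_{u_j}.
$$
The commutator of two flows is given by $[E,F]=F_*E-E_*F$, and
\begin{equation}\label{lin}
[E,F]_*=\p_E(F_*)-\p_F(E_*)-[E_*,F_*].
\end{equation}
So if $E,F$ have orders at most $n,m\ge1$, then $[E,F]$ has order at most $n+m-1$.

Let $F\in\cA$ be regular of order $n\ge2$ with separant $\kappa$, and let $Q$ be a series of order $r\ge2$ with $[F,Q]=0$. The coefficient of $D^{n+j-1}$ in (\ref{lin}) gives
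\begin{equation}\label{rec}
D\big(\kappa^{-j/n}Q_{u_j}\big)=H_j,\qquad 2\le j\le r.
\end{equation}
Here $H_j$ is a linear differential expression in $Q_{u_{j+1}},\dots,Q_{u_r}$ with coefficients in $\cA$, and $H_r=0$. Hence
\begin{equation}\label{sep}
Q_{u_r}=\mathrm{const}\cdot\kappa^{r/n}.
\end{equation}
A series $g$ of finite order is recovered from $Dg$, up to a constant, by the identity
\begin{equation}\label{inv}
g_{u_j}=\sum_{i\ge0}(-D)^i(Dg)_{u_{j+i+1}}.
\end{equation}

\begin{prop}\label{conv}
If $F\in\cA$ is regular of order $n\ge3$, then every formal series $Q$ of finite order with $[F,Q]=0$ converges.
\end{prop}

\begin{prf}
By (\ref{rec}), (\ref{inv}) and descending induction, $Q_{u_j}$ converges for $j\ge2$. So $Q$ is the sum of an element of $\cA$ and a formal series $\chi(u,u_1)$, and the series
$$
[F,\chi]=\chi_uF+\chi_{u_1}DF-\sum_{j\le n}F_{u_j}D^j\chi
$$
converges. Put $X=u_1\p_u$, $Y=\p_{u_1}$ and $Z=[Y,X]=\p_u$, with weights $1,1,2$. On $u_3=u_4=\dots=0$ we have $D^j\chi=(X+u_2Y)^j\chi$. Write $(X+u_2Y)^n=\sum_iu_2^iP_i$. Divide the displayed series by $\kappa$, restrict it to this subspace and take the coefficient of $u_2^i$. Since $n\ge3$, we obtain
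\begin{equation}\label{Pi}
P_i\chi=h_i+\sum_W h_{i,W}\,W\chi,\qquad 0\le i\le n,
\end{equation}
where $W$ runs over the words in $X,Y,Z$ of weight less than $n$, and the coefficients $h_i,h_{i,W}$ converge.

Let $U$ be the enveloping algebra of the Heisenberg algebra spanned by $X,Y,Z$, and let $M=U/\sum_iUP_i$. The space $M/ZM$ is the quotient of $\C[X,Y]$ by all monomials of degree $n$. Hence the graded module $M$ is finitely generated over $\C[Z]$. For $z\ne0$ the space $M/(Z-z)M$ is finite-dimensional and $[Y,X]=z$ on it, so it is zero by taking traces. Therefore $\dim M<\infty$.

Thus every word of large weight lies in $\sum_iUP_i$, and (\ref{Pi}) expresses its action on $\chi$ through words of smaller weight. It follows that finitely many of the series $W\chi$, including $\chi$, form a vector $y$ satisfying
$$
\p_uy=M_1y+g_1,\qquad \p_{u_1}y=M_2y+g_2
$$
with convergent coefficients. Solving the first equation on $u_1=0$ and then the second shows that $y$ converges.
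\end{prf}

Let $F$ be a formal series without constant term. Its $k$-th \emph{symbol} $F_k(\xi_1,\dots,\xi_k)$ is the coefficient of $\varepsilon_1\cdots\varepsilon_k$ in the value of $F$ on $u=\sum_i\varepsilon_ie^{\xi_ix}$ at $x=0$. This identifies homogeneous polynomials of degree $k$ in $u,u_1,\dots$ with symmetric polynomials in $\xi_1,\dots,\xi_k$. The series $F$ has order at most $r$ exactly when every $F_k$ has degree at most $r$ in $\xi_1$.

For a set $I$ of indices put $\xi_I=\sum_{i\in I}\xi_i$, and let $E_I$ be the symbol $E_{|I|}$ evaluated on the variables $\xi_i$, $i\in I$. Then
\begin{align*}
(F\circ E)_k&=\sum_{\{I_1,\dots,I_l\}}F_l(\xi_{I_1},\dots,\xi_{I_l})\,E_{I_1}\cdots E_{I_l},\\
(F_*E)_k&=\sum_{I\ne\emptyset}F_{k-|I|+1}\big(\xi_I,(\xi_j)_{j\notin I}\big)\,E_I,
\end{align*}
where the first sum runs over the partitions of $\{1,\dots,k\}$.

These formulae make sense for sequences of symmetric \emph{rational} functions, which we also call series. Such a series still acts on the sums $\sum_Ic_I\,e^{\xi_Ix}\prod_{i\in I}\varepsilon_i$ with $\varepsilon_i^2=0$, so the chain rule and the Jacobi identity remain valid. A series is \emph{local} if all its symbols are polynomials.

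\begin{dfn}
A quasi-Miura transformation is a series $\Phi$ with rational symbols and $\Phi_1=1$. It takes the vector field $E$ to $F$ if $F\circ\Phi=\Phi_*E$.
\end{dfn}

Quasi-Miura transformations form a group and preserve commutators. The local ones are the Miura transformations. We identify a polynomial $f(\xi)$ with the linear field $f(D)u$. Then
\begin{equation}\label{G}
[F,f]_k=G_fF_k,\qquad G_f=f(\xi_1+\dots+\xi_k)-f(\xi_1)-\dots-f(\xi_k).
\end{equation}
We write $G_r$ for $G_{\xi^r}$. The number $k$ of variables will be clear from the context.

\section{Commuting pairs and resonant hypersurfaces}\label{sec3}

Let $K$ be regular and let $S$ be a higher symmetry. By (\ref{sep}), the nonzero linear combinations of $K$ and $S$ are regular, and exactly two orders occur among them. Choose a nonzero combination $A$ that vanishes at the origin, and a combination $B$ of the other order. Denote their orders by $n$ and $m$. Thus $n,m\ge2$ and $n\ne m$.

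The flow of $B$ may move the constant solution of $A$, so we follow it. Let $\bar A(u),\bar B(u)$ be the restrictions of $A,B$ to constant functions. They satisfy $\bar A\bar B'=\bar A'\bar B$. Define $c(s)$ by $c'=\bar B(c)$ and $c(0)=0$. Then $\bar A(c(s))$ solves a homogeneous linear differential equation and vanishes at $s=0$, so it is zero.

Substituting $c(s)+u$ for $u$ in $A$ and in $B-c'(s)$, we get series $\tA,\tB$ without constant terms and with coefficients in $\cO=\C\{s\}$. They satisfy
\begin{equation}\label{zc}
\p_s\tA=c'\,\p_u\tA,\qquad \p_s\tA+[\tB,\tA]=0.
\end{equation}
Denote their symbols by $A_k,B_k$, and put $\omega=A_1$, $\Omega=B_1$. These two polynomials have degrees $n$ and $m$, also at $s=0$. The linear terms of (\ref{zc}) give
\begin{equation}\label{om}
\p_s\omega=0,\qquad c'(s)\,A_2(0,\xi)=0.
\end{equation}
If $B$ vanishes at the origin, then $c=0$ and nothing depends on $s$.

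From now on symbols lie in $\cO\otimes\C(\xi_1,\dots,\xi_k)$. The order of the pole of such a symbol along a hypersurface is the largest order among its components in a basis of $\cO$.

\begin{prop}\label{qt}
There is a unique quasi-Miura transformation $\Phi$ with $\tA\circ\Phi=\Phi_*\omega$. It also satisfies $\tB\circ\Phi=\p_s\Phi+\Phi_*\Omega$.
\end{prop}

\begin{prf}
The $k$-th symbol of the first equation expresses $G_\omega\Phi_k$ through $\Phi_2,\dots,\Phi_{k-1}$. For $k\ge2$ the polynomial $G_\omega$ is nonzero and independent of $s$, so $\Phi$ exists and is unique. Define $E$ by $\tB\circ\Phi=\p_s\Phi+\Phi_*E$. In the new variable the second relation in (\ref{zc}) reads $[E,\omega]=0$. By (\ref{G}), $E_k=0$ for $k\ge2$.
\end{prf}

For $f\in\C[\xi]$ define $Q^f$ by $Q^f\circ\Phi=\Phi_*f$. Linear fields commute, so
\begin{equation}\label{comm}
[Q^f,Q^g]=0,\qquad Q^\omega=\tA,\qquad \p_sQ^f+[\tB,Q^f]=0.
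\end{equation}
Write $T=\Phi_2$. In degrees two and three the definition of $Q^f$ says
\begin{align}
G_f\,T&=-Q^f_2,\label{two}\\
G_f\,\Phi_3&=-Q^f_3-\sum_{\mathrm{cyclic}}Q^f_2(\xi_1+\xi_2,\xi_3)\,T(\xi_1,\xi_2).\label{three}
\end{align}
The same formulae hold with $\tB$ in place of $Q^f$ and $G_\Omega-\p_s$ in place of $G_f$. Our task is to find polynomials $f$ for which $Q^f$ is local.

\begin{dfn}
An irreducible hypersurface $V\subset\C^k$ is resonant if $G_\omega$ vanishes on $V$ and $G_\Omega|_{s=0}$ is constant on $V$. The pair $(A,B)$ is odd if $\omega$ is odd and $\Omega|_{s=0}$ is odd up to an additive constant.
\end{dfn}

The line $\xi_1+\xi_2=0$ in $\C^2$ is resonant exactly when the pair is odd. We call the homogeneous part of highest degree of a polynomial its \emph{top form}. The top form of the equation of a resonant hypersurface divides both $G_n$ and $G_m$.

\begin{prop}\label{pole}
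Suppose that a symbol $F$ has a pole along $V$, while $G_\omega F$ and $(G_\Omega-\p_s)F$ have none. Then $V$ is resonant.
\end{prop}

\begin{prf}
The leading polar coefficient $\rho$ is a nonzero element of the integral domain $\cO\otimes\C(V)$. It satisfies $G_\omega\rho=0$ and $\p_s\rho=G_\Omega\rho$. The first equation gives $G_\omega|_V=0$. Along each prime divisor of a normal projective model of $V$, the order of vanishing is additive on $\cO\otimes\C(V)$ and is not lowered by $\p_s$. So $G_\Omega|_V$ has no poles on this model, and it depends only on $s$.
\end{prf}

Let $\varrho$ be a primitive cube root of unity, and put
$$
q=\xi_1^2+\xi_1\xi_2+\xi_2^2=(\xi_2-\varrho\xi_1)(\xi_2-\varrho^2\xi_1).
$$
We use the following theorem of Beukers \cite{B}: \emph{if $z\in\C$ satisfies $(1+z)^r=1+z^r$ for two different integers $r\ge2$, then $z(1+z)(1+z+z^2)=0$.} Note also that for $k=2$ the factors $\xi_1$, $\xi_2$ and $\xi_1+\xi_2$ occur in $G_r$ at most once. The homogeneous case of the next proposition is contained in \cite{SW1}.

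\begin{prop}\label{res}
Let $V\subset\C^k$ be resonant, $k\ge2$.
\begin{enumerate}
\item We have $k\le3$.
\item If $k=3$, then the pair is odd and $V$ is a plane $\xi_i+\xi_j=0$. This plane is a simple component of $G_\omega=0$.
\item If $k=2$, then every linear factor of the top form of $V$ divides $\xi_1\xi_2(\xi_1+\xi_2)q$. If $\xi_i$ is such a factor, then $V$ is the line $\xi_i=0$.
\end{enumerate}
\end{prop}

\begin{prf}
We set $s=0$ throughout.

1) The differentials of $G_\omega$ and $G_\Omega$ are linearly dependent along $V$. This means that the points $(\omega'(\xi_i),\Omega'(\xi_i))$, $1\le i\le k$, are collinear. If $k\ge4$, three of the $\xi_i$ are algebraically independent on $V$. This contradicts the linear independence of $1,\omega',\Omega'$.

2) Put $\tau=\xi_1+\xi_2$. Let $C$ be a common irreducible component of the projective plane curves $G_n=0$ and $G_m=0$. It meets the line $\tau=0$.

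Suppose that one of $n,m$ is even. Then the intersection point is $(0:0:1)$. At this point the curve $G_r=0$ is smooth. In the chart $\xi_3=1$ it is given by $\tau=\frac2r\xi_1^r+\cdots$ for even $r$ and by $\tau=0$ for odd $r$. These branches differ for $r=n$ and $r=m$, a contradiction.

So $n$ and $m$ are odd. Put $x=(\xi_1-\xi_2)/2$ and $y=\xi_3+\tau/2$. For odd $r$,
$$
\frac{G_r}{r\tau}=y^{r-1}-x^{r-1}+\frac{(r-1)(r-2)}{24}\,\tau^2\,(y^{r-3}-x^{r-3})+O(\tau^4).
$$
Thus $\tau$ is a simple factor of $G_r$. In the chart $x=1$ the remaining curve crosses $\tau=0$ along the smooth branches
$$
y=\zeta\Big(1+\frac{r-2}{24}(1-\zeta^{-2})\tau^2+\cdots\Big),\qquad \zeta^{r-1}=1 .
$$
A branch common to $r=n$ and $r=m$ has $\zeta=\pm1$, and it is then the line $y=\pm x$. Hence $C$ is one of the three lines $\xi_i+\xi_j=0$.

We may therefore assume that $\tau$ is a simple factor of the top form of $V$. By Hensel's lemma the equation of $V$ has a formal solution $\tau=\sum_{j\ge0}\tau_j$, where $\tau_j(\xi_1,\xi_3)$ is rational and homogeneous of degree $-j$. On this solution
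$$
G_\omega=\mathrm{const}\cdot\tau\,\big(\xi_3^{n-1}-\xi_1^{n-1}+\text{lower degrees}\big)-\omega(\xi_1)-\omega(-\xi_1),
$$
with a nonzero constant, and similarly for $\Omega$. If $\tau_j$ were the first nonzero term, both $\tau_j(\xi_3^{n-1}-\xi_1^{n-1})$ and $\tau_j(\xi_3^{m-1}-\xi_1^{m-1})$ would be independent of $\xi_3$. This is impossible. So $V$ is the plane $\tau=0$, and the same formula shows that the pair is odd.

3) The first assertion is the theorem of Beukers. If $\xi_2$ divides the top form, it is a simple factor, so $V$ has a branch on which $\xi_1\to\infty$ and $\xi_2$ is bounded. There
$$
G_\omega=\mathrm{const}\cdot\xi_2\,\xi_1^{n-1}(1+o(1))-\omega(0),
$$
and similarly for $\Omega$. Unless $\xi_2$ vanishes identically, both $\xi_2\xi_1^{n-1}$ and $\xi_2\xi_1^{m-1}$ have finite nonzero limits. This is impossible since $n\ne m$.
\end{prf}

\begin{cor}\label{local}
Suppose that $Q^f_2$ is a polynomial and, if the pair is odd, that $Q^f_3$ has no pole on the planes $\xi_i+\xi_j=0$. Then $Q^f$ is local.
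\end{cor}

\begin{prf}
Let $k\ge3$, and assume that $Q^f_l$ is a polynomial for $l<k$. By (\ref{comm}) and (\ref{G}), both $G_\omega Q^f_k$ and $(G_\Omega-\p_s)Q^f_k$ are polynomials. So the poles of $Q_k^f$ are resonant, and Proposition \ref{res} leaves none.
\end{prf}

\section{Computation of the poles and the proof of the main theorems}\label{sec-4}\label{sec4}

Let $\delta\in\C[\xi_1,\xi_2]$ be the least denominator of $T$. By (\ref{two}) it divides $G_\omega$, and by Proposition \ref{pole} its components are resonant. Let $\Delta$ be the least common multiple of $\delta$ and $\xi_1+\xi_2$ if the pair is odd, and let $\Delta=\delta$ otherwise. Then $\Delta$ also divides $G_\omega$ and has resonant components.

Since $T$ is symmetric, Proposition \ref{res} allows us to write
$$
\delta=(\xi_1\xi_2)^a\,\delta_0,\qquad \Delta=(\xi_1\xi_2)^a\,\Delta_0,\qquad a\in\{0,1\}.
$$
After scaling, $\delta_0$ and $\Delta_0$ are symmetric, with top forms
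\begin{equation}\label{top}
(\xi_1+\xi_2)^{b'}q^e\quad\text{and}\quad(\xi_1+\xi_2)^bq^e,\qquad 0\le b'\le b\le1 .
\end{equation}

\begin{thm}\label{list}
The polynomial $\Delta_0$ is one of
$$
1,\qquad \xi_1+\xi_2-\sigma,\qquad (\xi_1+\xi_2)(q+\nu),
$$
where $\sigma,\nu\in\C$.
\end{thm}

The proof compares the poles of $T$ with those of $\Phi_3$. We need three lemmas.

\begin{lem}\label{notboth}
The symbol $T$ cannot have poles on both lines $\xi_1=0$ and $\xi_1+\xi_2=0$. Consequently, if $f(0)=0$ and $Q_2^f$ is a polynomial, the sum in (\ref{three}) has no pole on the planes $\xi_i+\xi_j=0$.
\end{lem}

\begin{prf}
Assume that both poles occur. They are simple. Since $\xi_1$ is a simple factor of $G_\omega$, we have $A_2(0,\xi)\ne0$. By (\ref{om}), $c'=0$. So nothing depends on $s$, and $\tB=Q^\Omega$. By (\ref{two}), $G_f$ vanishes on both lines for $f=\omega$ and for $f=\Omega$, so these two polynomials are odd.

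Put $\tau=\xi_1+\xi_2$, and write
$$
T(\xi_1,\xi_2)=\frac{\rho_1(\xi_1)}{\tau}+O(1),\qquad T(\tau,\xi_3)=\frac{\rho_2(\xi_3)}{\tau}+O(1),\qquad \rho_1\rho_2\ne0 .
$$
For odd $f$ we have
\begin{align*}
G_f(\tau,\xi_3)&=\tau\,(f'(\xi_3)-f'(0))+O(\tau^2),\\
G_f(\xi_1,\xi_2,\xi_3)&=\tau\,(f'(\xi_3)-f'(\xi_1))+O(\tau^2).
\end{align*}
By (\ref{two}) and (\ref{three}), the coefficient of $\tau^{-2}$ in $\Phi_3$ equals
$$
\rho_1(\xi_1)\,\rho_2(\xi_3)\,\frac{f'(\xi_3)-f'(0)}{f'(\xi_3)-f'(\xi_1)}
$$
both for $f=\omega$ and for $f=\Omega$. These two expressions have different degrees in $\xi_1$, a contradiction.

For the second assertion, only the term $Q_2^f(\tau,\xi_3)T(\xi_1,\xi_2)$ can have a pole on $\tau=0$. If $T$ has a pole there, the pole is simple and $T$ is regular on $\xi_1=0$. Then $Q^f_2=-G_fT$ vanishes when its first argument is zero, which cancels the pole.
\end{prf}

\begin{lem}\label{den}
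The symbol $\Delta(\xi_1,\xi_2)\Delta(\xi_1,\xi_3)\Delta(\xi_2,\xi_3)\,\Phi_3$ is a polynomial.
\end{lem}

\begin{prf}
Let $V$ be an irreducible surface along which $\Phi_3$ has a pole. We use (\ref{three}) with $f=\omega$.

If the pair is odd and $V$ is a plane $\xi_i+\xi_j=0$, then the right hand side is regular along $V$ by Lemma \ref{notboth}. The pole is then simple by Proposition \ref{res}, and it is cancelled by $\Delta(\xi_i,\xi_j)$.

In all other cases $V$ is not resonant. By Proposition \ref{pole}, the right hand side of (\ref{three}) or of its analogue for $\tB$ has a pole along $V$. So we may assume that $V=C\times\C$, where $C$ is a component of $\delta(\xi_1,\xi_2)=0$ other than the line $\xi_1+\xi_2=0$. On $V$ we have
\begin{equation}\label{restr}
G_\omega(\xi_1,\xi_2,\xi_3)=G_\omega(\xi_1+\xi_2,\xi_3),
\end{equation}
and this function is not identically zero. Hence the order of the pole of $\Phi_3$ is at most that of the right hand side of (\ref{three}), which is cancelled by the three factors $\delta(\xi_i,\xi_j)$.
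\end{prf}

\begin{lem}\label{boot}
Let $C$ be a component of $\delta=0$ on which $\xi_1$, $\xi_2$ and $\xi_1+\xi_2$ are nonconstant. Then, as polynomials in $y$ over the function field $\C(C)$,
\begin{equation}\label{div}
\delta_0(\xi_1+\xi_2,y)\quad\text{divides}\quad\Delta_0(\xi_1,y)\,\Delta_0(\xi_2,y).
\end{equation}
\end{lem}

\begin{prf}
Let $h$ be the equation of $C$, let $l$ be its multiplicity in $\delta$, and let $\rho\ne0$ be the restriction of $h^lT$ to $C$. Multiply (\ref{three}) for $f=\omega$ by $h(\xi_1,\xi_2)^l$ and restrict to $C\times\C$. Only one term on the right survives. By (\ref{restr}) and (\ref{two}),
$$
h^l\,\Phi_3(\xi_1,\xi_2,y)\big|_{C\times\C}=\rho\;T(\xi_1+\xi_2,y).
$$
Regard both sides as rational functions of $y$ over the fraction field of $\cO\otimes\C(C)$. By Lemma \ref{den}, the denominator of the left side divides $\Delta(\xi_1,y)\Delta(\xi_2,y)$. Since $\xi_1+\xi_2$ is nonconstant on $C$, the reduced denominator of the right side is $\delta(\xi_1+\xi_2,y)$. Finally $y$ does not divide $\delta_0(\xi_1+\xi_2,y)$, so the powers of $y$ can be dropped.
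\end{prf}

\begin{prf}[Proof of Theorem \ref{list}]
If $e=0$, the claim follows from (\ref{top}). Let $e\ge1$. Take a component $C$ of $\delta=0$ with a branch on which $\xi_1\to\infty$ and $\xi_2/\xi_1\to\varrho$. Lemma \ref{boot} applies to $C$. The polynomials in (\ref{div}) are monic in $y$. Since $1+\varrho=-\varrho^2$, the ratios $y/\xi_1$ for their roots have the following limits along the branch:
$$
\begin{array}{l|l|l}
 & \text{limits, each of multiplicity } e & \text{remaining limit}\\ \hline
\delta_0(\xi_1+\xi_2,y) & -1,\ -\varrho & \varrho^2\ \ (b'\text{ times})\\
\Delta_0(\xi_1,y) & \varrho,\ \varrho^2 & -1\ \ (b\text{ times})\\
\Delta_0(\xi_2,y) & \varrho^2,\ 1 & -\varrho\ \ (b\text{ times})
\end{array}
$$
Counting the limit $-1$ in (\ref{div}) gives $e\le b$. Hence $e=b=1$.

Let $L$ be the component of $\Delta_0=0$ whose top form contains $\xi_1+\xi_2$. Suppose that $L$ is not a line. Then it is a component of $\delta=0$ to which Lemma \ref{boot} applies. It has a branch on which $\xi_1,\xi_2\to\infty$ while $\xi_1+\xi_2$ is bounded. Along this branch the roots of $\delta_0(\xi_1+\xi_2,y)$ are bounded, whereas all roots of $\Delta_0(\xi_1,y)\Delta_0(\xi_2,y)$ tend to infinity. This contradicts (\ref{div}). So $L$ is a line, and
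$$
\Delta_0=(\xi_1+\xi_2-\sigma)\,h,\qquad h=q+\mu(\xi_1+\xi_2)+\nu,
$$
where $h$ divides $\delta_0$.

Now return to $C$, which lies in $h=0$, and put $\tau=\xi_1+\xi_2$. The two roots of $h(\tau,y)$ have the limits $-1$ and $-\varrho$. By the table and (\ref{div}), they must be $\sigma-\xi_1$ and $\sigma-\xi_2$. Thus on $C$
$$
y^2+(\tau+\mu)y+\tau^2+\mu\tau+\nu=(y+\xi_1-\sigma)(y+\xi_2-\sigma).
$$
The coefficients of $y$ give $\mu=-2\sigma$. The constant terms, together with the equation $\tau^2+\mu\tau+\nu=\xi_1\xi_2$ of $h=0$, give $\sigma(\sigma-\tau)=0$. Since $\tau$ is nonconstant on $C$, we get $\sigma=\mu=0$.
\end{prf}

The inequality $e\le b$ is what excludes hierarchies starting at order seven. In the homogeneous case this required a separate explicit computation \cite{SW1}.

\medskip
\begin{prf}[Proof of Theorem \ref{main1}]
In the three cases of Theorem \ref{list} put $\Sigma=\Sigma_2,\Sigma_3,\Sigma_5$ respectively. The components of $\Delta$ are resonant. So $n$ and $m$ are odd in the second and third cases. In the third case we also have $G_n(1,\varrho)=G_m(1,\varrho)=0$, so $n$ and $m$ are prime to $3$. Thus $n,m\in\Sigma$ in all cases.

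\emph{Step 1: the linear parts.} For each $r\in\Sigma$ we give a polynomial $f$ of degree $r$ such that $f(0)=0$ and $\Delta$ divides $G_f$. In the first case take $f=\xi^r$. In the second take
$$
f=(\xi-\sigma/2)^r+(\sigma/2)^r,
$$
which satisfies $f(\xi)+f(\sigma-\xi)=f(\sigma)$. In the third put $p(\xi)=\xi^3+\nu\xi$ and take
$$
f=\xi\,p^{2j}\quad(r=6j+1),\qquad f=\big(\xi^2+\tfrac23\nu\big)\,p^{2j+1}\quad(r=6j+5).
$$
These polynomials are odd. On the conic $q+\nu=0$ the three numbers $\xi_1$, $\xi_2$, $-\xi_1-\xi_2$ have the same value of $p$, their sum is zero, and the sum of their squares is $-2\nu$. Hence $G_f$ vanishes on the conic. As $\Delta$ is squarefree, it divides $G_f$ in each case.

\emph{Step 2: locality.} By (\ref{two}), $Q^f_2$ is a polynomial. Suppose that the pair is odd. Then $\xi_1+\xi_2$ divides $\Delta$, so $f$ is odd and $G_f(\xi_1,\xi_2,\xi_3)$ vanishes on the planes $\xi_i+\xi_j=0$. By Lemma \ref{den}, $G_f\Phi_3$ is regular along these planes. By Lemma \ref{notboth} and (\ref{three}), so is $Q_3^f$. Corollary \ref{local} now shows that $Q^f$ is local, whether or not the pair is odd. Let $Q$ be its value at $s=0$. Then $[A,Q]=0$.

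\emph{Step 3: the order.} We show by induction on $k$ that $Q_k$ has degree at most $r$ in $\xi_1$. For $k\ge2$, the polynomial $G_\omega Q_k$ is a sum of symbols of commutators of terms of $A$ with terms of $Q$ of degree less than $k$. By (\ref{lin}) its degree in $\xi_1$ is at most $n+r-1$. The degree of $G_\omega$ in $\xi_1$ is $n-1$, which completes the induction. Thus $Q$ has order $r$.

\emph{Step 4: commutation with $B$.} The series $E=[B,Q]$ commutes with $A$. Its constant term is $c'(0)f(0)=0$, and its first symbol is $c'(0)Q_2(0,\xi)$. If $c'(0)\ne0$, then (\ref{om}) shows that $T$ is regular on $\xi_1=0$, and (\ref{two}) gives $Q_2(0,\xi)=0$. So $E$ has no terms of degree less than two. Its lowest symbol is annihilated by $G_\omega$, hence $E=0$.

One of $A,B$ has order at least three, so $Q$ converges by Proposition \ref{conv}. Since $K$ is a combination of $A$ and $B$, we have found symmetries $Q^{(r)}$ of $K$ for all $r\in\Sigma$. They vanish at the origin, and they commute by (\ref{comm}).

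\emph{Step 5: all symmetries.} We have shown that for every higher symmetry $S$, the orders of $K$ and $S$ lie in one of the sets $\Sigma_2\supset\Sigma_3\supset\Sigma_5$, all of whose elements are orders of symmetries. Choose $S$ for which this set is largest. It is then the set of all orders $r\ge2$ of symmetries. By (\ref{sep}), the order of any symmetry can be lowered to at most one by subtracting multiples of the $Q^{(r)}$. Finally, the lowest $Q^{(r)}$ has order $2$, $3$ or $5$, is regular by (\ref{sep}), and commutes with $K$ and with all the others.
\end{prf}

\begin{prf}[Proof of Theorem \ref{main2}]
Only one direction needs proof. Let $K,K'$ be related modulo degree four. They have the same linear part $\omega$. By the preceding proof, each has a higher symmetry that vanishes at the origin and has order different from $\deg\omega$. We use these symmetries as $B$, with $A=K$ and $A=K'$ respectively, so that nothing depends on $s$.

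Let $\Phi,\Phi'$ be the transformations of Proposition \ref{qt}, and put $\Psi=\Phi'\circ\Phi^{-1}$. By the uniqueness of $\Phi'$ in each degree, $\Psi$ agrees with the given Miura transformation up to degree three. So $\Psi_2$ and $\Psi_3$ are polynomials.

Let $B$ be the chosen symmetry of $K$, with linear part $\Omega$. Define $Q'$ by $Q'\circ\Phi'=\Phi'_*\Omega$. Then
$$
K'\circ\Psi=\Psi_*K,\qquad Q'\circ\Psi=\Psi_*B.
$$
The second equation shows that $Q'_2$ and $Q'_3$ are polynomials. Hence $Q'$ is local, by Corollary \ref{local} applied to $K'$. If $k\ge4$ and $\Psi_l$ is a polynomial for $l<k$, the two equations show that $G_\omega\Psi_k$ and $G_\Omega\Psi_k$ are polynomials. By Propositions \ref{pole} and \ref{res}, so is $\Psi_k$.
\end{prf}

\begin{prf}[Proof of Corollary \ref{maincor}]
Let $Q$ be a symmetry of (\ref{poly}). Since $\kappa=1$, equation (\ref{rec}) also holds for $j=1$, and its coefficients are polynomial. By (\ref{inv}), $Q$ is the sum of a polynomial and a germ $\chi(u)$. So $[K,\chi]$ is a polynomial. Its coefficient of $u_1^N$ is $L\chi$, where $L=-\p_u^N+\cdots$ is a differential operator with polynomial coefficients that depends only on $K$. This operator has finite-dimensional kernel on $\C\{u\}$ and finite-dimensional cokernel on $\C[u]$. Hence the germs $\chi$ span a finite-dimensional space modulo $\C[u]$. So the polynomial symmetries have finite codimension among all symmetries, and Theorem \ref{main1} applies.
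\end{prf}

\section{Some examples}\label{sec5}

We first show that all cases of Theorem \ref{list} occur. The Burgers equation $u_t=u_2+2uu_1$ has $T=-(\xi_1+\xi_2)/(\xi_1\xi_2)$ and $\Delta_0=1$. For an equation of order three of the form
$$
u_t=u_3+\alpha\,uu_1+\beta\,u_1^2+(\text{terms of degree}\ge3)
$$
we find
$$
T=-\frac{\alpha}{3\xi_1\xi_2}-\frac{2\beta}{3(\xi_1+\xi_2)} .
$$
The KdV equation and its potential form have one of these two poles each, and both have $\Delta_0=\xi_1+\xi_2$. If $\alpha\beta\ne0$, Lemma \ref{notboth} shows that there is no higher symmetry, whatever the remaining terms are.

A nonzero $\sigma$ cannot be seen on homogeneous equations. It occurs for
\begin{equation}\label{ex}
u_t=u_3-3u_2-\frac34\,\frac{(u_2-2u_1)^2}{u_1-2u},
\end{equation}
which is regular at $u=1$. There
$$
\omega=\xi^3-3\xi^2,\qquad T=-\frac{(\xi_1-2)(\xi_2-2)}{4(\xi_1+\xi_2-2)},
$$
so $\sigma=2$. The substitution $(e^{-2x}u)_x=\phi^2$ takes (\ref{ex}) to $\phi_t=\phi_3-3\phi_1-2\phi$. The flow $\phi_s=\phi_5$ conserves the density $\phi^2$, and it lifts to a higher symmetry of (\ref{ex}).

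The third case is realized by the Sawada--Kotera equation
$$
u_t=u_5+5uu_3+5u_1u_2+5u^2u_1 .
$$
At the constant $u=c$ it has
$$
\omega=\xi^5+5c\,\xi^3+5c^2\xi,\qquad T=-\frac{\xi_1^2+\xi_2^2+2c}{\xi_1\xi_2\,(q+3c)},
$$
so $\nu=3c$.

Our last example shows that regularity cannot be dropped from Theorem \ref{main1}. Consider the linear equation $v_t=Lv$ with $L=\p_y^4+y$. The point transformation $x=\log v$, $u=y$ turns it into
\begin{equation}\label{sing}
u_t=-u_1\,e^{-x}\big(u_1^{-1}\p_x\big)^4e^{x}-uu_1 .
\end{equation}
This equation does not contain $x$, but it is singular on $u_1=0$. The flows $L^jv$ give symmetries of (\ref{sing}) of orders $4j$.

No other order $r\ge2$ occurs. Indeed, for a linear equation (\ref{lin}) shows by descending induction that every symmetry has the form $Mv+g(y)$, where $M$ is a differential operator commuting with $L$. Since $[\p_y,L]=1$, the operator $[\p_y,M]$ also commutes with $L$, and it has lower order. By induction it is a polynomial in $L$. Subtracting a polynomial in $L$ from $M$, we get an operator that commutes with $\p_y$ and $L$, hence with $y$, and is therefore constant. So (\ref{sing}) is integrable but has no symmetry of order $2$, $3$ or $5$.

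\section{Concluding remarks}

For a regular scalar equation, one higher symmetry confines the poles of the linearizing quasi-Miura transformation in degree two to at most three lines and a conic. These poles determine a full hierarchy of symmetries, which starts at order $2$, $3$ or $5$. We add two remarks on what remains open.

\medskip
\noindent\emph{Remark 1.} The constant jet is used to make the linear parts into operators with constant coefficients. Some singular equations can be brought to this form. For instance, if $K$ and $S$ do not depend on $u$, the substitution $u\mapsto u+cx$ moves the jet $(0,c,0,\dots)$ to the origin. This covers the Schwarzian KdV equation. It does not cover the general Krichever--Novikov equation or (\ref{sing}). For such equations the following part of the conjecture of Fokas is not proved here.

\begin{cjt}
An analytic equation $u_t=K(x,u,\dots,u_N)$ with one higher symmetry is integrable near any point at which its separant does not vanish.
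\end{cjt}

\noindent\emph{Remark 2.} Differential-difference equations have a similar symbolic calculus \cite{MNW}, with products of the variables in place of sums. The arguments of Propositions \ref{qt} and \ref{pole} and of Lemma \ref{boot} do not rely on the theorem of Beukers. It would be interesting to know whether a multiplicative version of (\ref{div}) is enough to produce infinitely many symmetries of a lattice equation from one.

\end{document}
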